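\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Expansive homeomorphisms of three-manifolds]{Classification of orientable three-manifolds with expansive homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed orientable 3-manifold carries an expansive homeomorphism if and only if it is $\T^3$ or a finite cover of $\T^3\#\T^3$. We also prove that, in any closed orientable 3-manifold, a transitive expansive attractor with a two-dimensional unstable set is derived from Anosov.
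\end{abstract}

\maketitle

\section{Introduction}

Two examples lie behind this paper. The first is a hyperbolic automorphism of the 3-torus. The second is due to Franks and Robinson \cite{FR}. They split open an unstable plane of such an automorphism, which leaves a two-dimensional attractor and a source, and join the result to a copy of itself running backwards in time. A careful choice of the joining gives an expansive diffeomorphism of $\T^3\#\T^3$, and a power of it lifts to any finite cover. We prove that no other closed orientable 3-manifold carries an expansive homeomorphism. This is the counterpart of the theorem of Hiraide \cite{Hi1} and Lewowicz \cite{Le}, by which the closed orientable surfaces with expansive homeomorphisms are $\T^2$ and the finite covers of $\T^2\#\T^2$.

Earlier results in dimension three assume recurrence or hyperbolicity. Vieitez showed that an expansive homeomorphism is conjugate to a toral automorphism if its topologically hyperbolic periodic points are dense (\cite{V1}, \cite{V3}; see \cite{ABP} for higher dimensions), or if it is a $C^{1+\theta}$ diffeomorphism without wandering points \cite{V2}. Closest to our theorem is the work of Fisher and J.~Rodriguez Hertz \cite{FRH}, following \cite{RUV}: an orientable 3-manifold with a quasi-Anosov diffeomorphism is a connected sum of tori and handles. Quasi-Anosov diffeomorphisms satisfy Axiom A, and that work rests on the spectral decomposition and on Plykin's description \cite{Pl} of hyperbolic attractors of codimension one. Neither is available for homeomorphisms. Local stable sets need not even be locally connected \cite{Ar}, and in \cite{Ar} the existence problem is listed as open already for the sphere.

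Our route goes through attractors. Barge and Martensen \cite{BM}, confirming a conjecture of F.~and J.~Rodriguez Hertz \cite{RH}, showed that a nontrivial transitive expansive attractor in a surface can be zipped up to a pseudo-Anosov map. We prove the corresponding statement one dimension higher. We then use Smith theory to show that sets of this kind account for all the topology of the manifold, apart from handles. Thus $\T^3\#(S^1\times S^2)$ and $\T^3\#\T^3\#\mathbb{RP}^3$, for instance, have no expansive homeomorphisms, and a closed orientable 3-manifold has one exactly when it has a quasi-Anosov diffeomorphism.

\section{Definitions, the main theorems, and an example}

Throughout, $M$ is a closed connected oriented 3-manifold with a Riemannian distance $d$, and $f:M\to M$ is a homeomorphism.

\begin{definition}
A nonempty compact invariant set $A$ is an \emph{attractor} if it has a compact neighborhood $U$ with $f(U)\subset U$ and $\bigcap_{n\ge0}f^n(U)=A$. It is \emph{expansive} if there is $\alpha>0$ with $\sup_{n\in\Z}d(f^nx,f^ny)>\alpha$ for all $x\ne y$ in $A$. It is \emph{transitive} if it is the $\omega$-limit set of one of its points. We allow $A=M$, and $f$ is \emph{expansive} if $M$ is an expansive attractor.
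\end{definition}

\begin{definition}
A compact invariant set $\Lambda$ is \emph{derived from Anosov} if there are homeomorphisms of compact metric spaces $\hat\Lambda$ and $Z$, and equivariant continuous surjections $\Lambda\leftarrow\hat\Lambda\to Z$, such that:
\begin{enumerate}
\item $Z$ is a finite disjoint union of 3-tori, and a power of its homeomorphism is conjugate on each of them to a hyperbolic automorphism with two-dimensional unstable direction;
\item $\hat\Lambda\to\Lambda$ is one-to-one, except that finitely many periodic points have finitely many preimages;
\item $\hat\Lambda\to Z$ is two-to-one over the unstable planes of finitely many periodic points, with fibers shrinking at infinity in these planes, and is one-to-one elsewhere.
\end{enumerate}
We call $Z$ the \emph{model} of $\Lambda$.
\end{definition}

\begin{theorem}\label{main}
The manifold $M$ admits an expansive homeomorphism if and only if it is $\T^3$, or a connected sum of at least two copies of $\T^3$ and any number of copies of $S^1\times S^2$.
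\end{theorem}

The other two theorems describe the dynamics responsible for the tori.

\begin{theorem}\label{attr}
Let $A\subset M$ be a transitive expansive attractor. If the unstable set of some point of $A$ has topological dimension at least two, then $A$ is derived from Anosov.
\end{theorem}

\begin{theorem}\label{dyn}
Let $f$ be expansive and not conjugate to a hyperbolic automorphism of $\T^3$. Then there are finitely many sets, each derived from Anosov for $f$ or for $f^{-1}$, with both kinds occurring, such that the components of their models correspond bijectively to the $\T^3$ summands of $M$. Every transitive attractor of $f$ is one of these sets.
\end{theorem}

\begin{remark}
For a nonorientable manifold, Theorem~\ref{main} applies to the orientation cover, but we do not decide which quotients occur. Nor do we classify the orbits that travel between the sets of Theorem~\ref{dyn}. By \cite{Ar}, their stable sets can be wild.
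\end{remark}

\begin{example}\label{ex}
The diffeomorphism of $\T^3\#\T^3$ constructed in \cite{FR} is quasi-Anosov, hence expansive \cite{Ma}. Take a finite connected bipartite graph, with $k\ge2$ vertices and first Betti number $j\ge0$; all such pairs $(k,j)$ occur. Replace each vertex of valence $v$ by a $v$-fold cyclic cover of the punctured 3-torus, which is a 3-torus with $v$ punctures, and glue as the edges prescribe. The result covers $\T^3\#\T^3$ and is the connected sum of $k$ tori and $j$ copies of $S^1\times S^2$. Every finite cover of $\T^3\#\T^3$ has this form. A finitely generated group has finitely many subgroups of a given index, so a power of the diffeomorphism lifts, and the lift is expansive. This proves the ``if'' part of Theorem~\ref{main}.
\end{example}

To recover such a picture from a bare homeomorphism, we study \emph{walls}: pieces of unstable sets that separate locally, at every point and scale. A degree argument shows that stable continua cross every wall. Minimal families of walls then turn out to be laminations by planes, which zip up to Anosov tori. Outside their basins, and away from the stable walls, all stable sets are acyclic. Smith theory converts this into a statement about the cohomology of $M$, which we apply in all finite covers. The use of separation to make stable and unstable sets meet goes back to \cite{Hi1}, \cite{Le}, \cite{V1} and \cite{ABP}. The pairing of boundary leaves is modeled on \cite{Pl} and \cite{GZ}, and the zipping on \cite{BM}.

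\section{Walls}

In Sections 3--6, $A$ is an expansive attractor. We decrease $\alpha$ so that the closed $\alpha$-neighborhood of $A$ lies in $\Int U$, and put $\eps=\alpha/2$. Let $W^s_\eta(y)$ be the set of $z$ with $d(f^ny,f^nz)\le\eta$ for all $n\ge0$, and define $W^u_\eta(y)$ using $n\le 0$. Note that $W^u_\alpha(x)\subset A$ for $x\in A$.

By compactness, for each $\eta>0$ there is $n$ such that $d(f^ny,f^nz)<\eta$ whenever $y\in U$ and $d(f^jy,f^jz)\le\alpha$ for $0\le j\le 2n$. So local stable sets of points of $U$ shrink uniformly under $f$, and local unstable sets of points of $A$ shrink uniformly under $f^{-1}$. With uniform continuity, this also gives $\delta_0\in(0,\eps)$, smaller than the injectivity radius, with the following property for $y\in U$:
\begin{equation}\label{ends}
\begin{gathered}
\text{if $d(f^jy,f^jz)\le\alpha$ for $0\le j\le n$, and $d(f^jy,f^jz)\le\delta_0$ for $j=0,n$,}\\
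\text{then $d(f^jy,f^jz)<\eps$ for $0\le j\le n$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{finite}
An invariant set covered by finitely many sets $W^u_\eps(x)$, $x\in A$, is finite.
\end{lemma}

\begin{proof}
Iterating backwards covers it by a fixed number of arbitrarily small sets.
\end{proof}

For $A=M$ the next lemma is due to Hiraide and Lewowicz.

\begin{lemma}\label{continua}
Each $y\in\Int U$ lies in a continuum in $W^s_\eps(y)$ that reaches distance $\delta_0$ from $y$.
\end{lemma}

\begin{proof}
Let $Q_n$ be the set of $z$ with $d(f^jy,f^jz)\le\eps$ for $0\le j\le n$ and $d(f^jy,f^jz)\le\delta_0$ for $j=0,n$. If the component of $y$ in $Q_n$ reaches distance $\delta_0$ for infinitely many $n$, take a Hausdorff limit. Otherwise, by \eqref{ends}, for large $n$ the $f^{-n}$-image of a radius of $B(f^ny,\delta_0)$ cannot leave $Q_n$. Then $\omega(y)$ lies in
\[J=\{z\in A: B(f^jz,\delta_0)\subset W^u_\eps(f^jz)\text{ for all }j\in\Z\},\]
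which is finite by Lemma~\ref{finite}. So $y$ is asymptotic to a periodic point $z\in J$, and $f^ny\in W^u_\eps(f^nz)$ for large $n$. This forces $y=z$. The lemma thus holds off $J$, and it holds on $J$ by taking limits.
\end{proof}

Put $\rho=\delta_0/10$. A \emph{ball} will be a metric ball of radius at most $2\rho$ in $\Int U$. By \eqref{ends}, $y\in W^s_\eps(z)$ is a closed equivalence relation on any ball. Its classes are the \emph{stable plaques}. The \emph{unstable plaques} partition the part of the ball in $A$ in the same way. \emph{A stable plaque and an unstable plaque have at most one common point.} For $x\in A$ we write $B(x)=B(x,\rho)$, and $\Pi^s(x)$, $\Pi^u(x)$ for the plaques of $x$ in $B(x)$.

The \emph{leaves} $L^s(x)$ and $L^u(x)$ are the global stable and unstable sets. We topologize them so that plaques of open balls, and their iterates, are open subsets. Leaves are locally compact, and compact subsets of an unstable leaf shrink under backward iteration. By Lemma~\ref{continua}, unstable plaques are nowhere dense, so unstable leaves have dimension at most two.

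Fix a field $\F$ with a prime number $\nu$ of elements. Cohomology is \v Cech cohomology with coefficients in $\F$; see \cite{Br} for the general facts we use. Let $\Pi$ be an unstable plaque of an open ball $B$. Then $H^1(B,B\setminus\Pi)$ is the group of \emph{colorings}, that is, locally constant functions $B\setminus\Pi\to\F$, modulo constants. By duality it is the Borel--Moore group $H^{BM}_2(\Pi)$. As two is the top dimension, these groups form a sheaf on each unstable leaf, whose sections over an open set $V$ form $H_2^{BM}(V)=H^2_c(V)^*$. We call the sections \emph{cycles}.

A color is \emph{adjacent} to a point if it occurs in every neighborhood of the point. The support $|\sigma|$ of a cycle $\sigma$ consists of the points with at least two adjacent colors, and we always extend a coloring to the complement of its support. A cycle can be cut down to any clopen part of its support. A cycle defined off a finite set extends uniquely across that set.

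\begin{definition}
An (unstable) \emph{wall} is a nonzero cycle on a whole unstable leaf. It passes \emph{through} the points of its support. We write $\cU$ for the union of the supports of all walls.
\end{definition}

\begin{lemma}\label{cross}
Let $\Sigma$ be a closed subset of an unstable plaque of an open ball $B$, and let $\chi$ be a locally constant function on $B\setminus\Sigma$ with finitely many values. Suppose at least two values are adjacent to $x\in\Sigma$, and let $a$ be one of them. Let $B'\subset B$ be a closed ball with $x$ in its interior. Then the stable plaque of $x$ in $B'$ contains a continuum from $x$ to $\partial B'$ on which $\chi=a$, except at $x$.
\end{lemma}

\begin{proof}
Let $\Omega=\chi^{-1}(a)$ and let $S$ be the stable plaque of $x$ in $B'$. Since $\bar\Omega\cap B\subset\Omega\cup\Sigma$ and $S\cap\Sigma=\{x\}$, it suffices to show that the component of $x$ in $S\cap\bar\Omega$ meets $\partial B'$. If it does not, there is an open $V\ni x$, with $\bar V\subset\Int B'$, whose frontier misses $S\cap\bar\Omega$. Put $K=S\cap\bar\Omega\cap V$.

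Every $y\in\bar\Omega$ close to $K$ lies in the stable plaque of a point $\pi(y)\in\Sigma\cap\bar V$. Otherwise Lemma~\ref{continua} would join points of $\Omega$, converging to a point of $K$, to the frontier of $V$ by stable continua that miss $\Sigma$ and so stay in $\Omega$. In the limit this gives a point of $S\cap\bar\Omega$ on the frontier. The point $\pi(y)$ is unique, and therefore continuous in $y$.

Choose an open $V'\supset K$, with $\bar V'\subset V$, such that $\pi$ is defined on $\bar\Omega\cap\bar V'$. Extend $\pi$ to $\bar V'$ by the identity off $\Omega$. The extension is continuous because $\pi$ fixes the points of $\Sigma$. Since $\pi^{-1}(x)\subset K$, the degree of $\pi|V'$ over $z$ is the same for all $z$ near $x$. If $z\in\Omega$ the degree is $0$, since $\pi$ omits $\Omega$. If $z$ has another color the degree is $1$, since $z$ is its own only preimage and $\pi$ is the identity near $z$. This is a contradiction.
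\end{proof}

\begin{lemma}\label{limit}
Let $x_i\to x$ in $A$, and let $\sigma_i$ be cycles on open sets $V_i\subset L^u(x_i)$ with $x_i\in|\sigma_i|$. Suppose that, for each $n\ge0$ and all large $i$, $f^{-n}V_i$ contains the plaque of $f^{-n}x_i$ in $B(f^{-n}x_i,2\rho)$. Then a subsequence converges to a wall $\sigma$ through $x$, in the following sense. In each ball $B(f^{-n}x)$, $n\ge0$, the supports of the colorings given by $f^{-n}\sigma_i$ on these plaques converge to the support of the coloring given by $f^{-n}\sigma$, and off that support the colorings converge.
\end{lemma}

\begin{proof}
A compact subset of $B(f^{-n}x)\setminus\Pi^u(f^{-n}x)$ misses the plaque of $f^{-n}x_i$ for large $i$. As $\F$ is finite, a diagonal argument makes the colorings converge on these open sets, for all $n$. The limits are cycles on the sets $f^n\Pi^u(f^{-n}x)$, which cover $L^u(x)$. They agree on overlaps because the approximating colorings do. So they define a cycle $\sigma$.

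A point with two adjacent limit colors is clearly a limit of points of the supports. Conversely, let points $y_i$ of the supports converge to $y$. By Lemma~\ref{cross}, stable continua of two different colors and of a fixed size issue from $y_i$. Their limits are stable continua that meet the limit plaque only in $y$, so both colors are adjacent to $y$. In particular $x\in|\sigma|$.
\end{proof}

It follows that $\cU$ is compact. Call a nonempty compact invariant set \emph{saturated} if it is a union of supports of walls. By Lemma~\ref{limit}, the closure of the orbit of the support of a wall is saturated, and so is the upper limit of a sequence of saturated sets. Hence each saturated set contains a minimal one, which we call a \emph{minimal set}.

\section{Local product structure}

Fix $x\in A$ and $r\le\rho/2$. Put $B=B(x,r)$ and $B'=\bar B(x,r/2)$. For $y\in B'$, let $C(y)$ be the component of $y$ in its stable plaque in $B'$, and put $C=C(x)$. Cover $C\cap\partial B'$ by finitely many open balls $E_j$ centered on it, with closures in $B\setminus\Pi^u(x)$, and let $E=\bigcup E_j$. Choose $\delta\in(0,r/2)$ so that $C(y)\cap\partial B'\subset E$ for all $y\in B(x,\delta)$, and so that unstable plaques of $B$ meeting $B(x,\delta)$ miss $E$.

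A cycle on such a plaque has a \emph{type}: the restriction of its coloring to $E$, modulo constants. There are finitely many types. The cycle is a \emph{sheet} if its support meets $B(x,\delta)$.

\begin{lemma}\label{sheet}
Let $\chi$ be a sheet with support $\Sigma$.
\begin{enumerate}
\item Every value of $\chi$ on $B(x,\delta)$ is taken on $E$. In particular the type of $\chi$ is not constant.
\item $\Sigma$ meets $C$ in exactly one point $t$. Two cycles on the plaque of $t$ that agree near $t$ have the same type, and two with the same type agree in $B(x,\delta)$.
\item A locally constant function on $\Sigma$ is constant on $\{t\}\cup(\Sigma\cap B(x,\delta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each value on $B(x,\delta)$ is adjacent to some $y\in\Sigma\cap B(x,\delta)$, so it is taken on $C(y)\cap\partial B'$ by Lemma~\ref{cross}. This proves (1). The continuum $C$ meets every $E_j$, so it meets the support of any cycle of nonconstant type; and it meets a plaque at most once. Applying this and (1) to $\chi$ and to differences of cycles gives (2). For (3), a clopen part of $\Sigma$ that meets $B(x,\delta)$ supports a sheet, and so contains $t$.
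\end{proof}

In particular, walls have only finitely many germs at $x$. Call $y\in\cU$ \emph{singular} if there are two walls, possibly equal, whose joint coloring $(\chi,\chi')$ has at least three values adjacent to $y$. Otherwise $y$ is \emph{regular}. At a regular point each wall through it has exactly two adjacent colors, and any two such walls have proportional germs.

\begin{lemma}\label{sing}
There are finitely many singular points.
\end{lemma}

\begin{proof}
Let $y,y'\in B(x,\delta)$ be singular, by virtue of pairs of walls with the same pair of types. By Lemma~\ref{cross}, $C(y)$ contains three continua from $y$ to $E$, disjoint except at $y$, whose ends have three different joint colors. The plaque of $y'$ must meet the union of any two of them. It meets $C(y)$ at most once, so it contains $y$. Thus the singular set is covered by finitely many plaques, and Lemma~\ref{finite} applies.
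\end{proof}

For the rest of this section and the next, $\Lambda$ is a minimal set.

\begin{lemma}\label{perfect}
Each $x\in\Lambda$ is a limit of points of $\Lambda\setminus\Pi^u(x)$.
\end{lemma}

\begin{proof}
The points with this property form a closed invariant set $\Lambda'$. It is nonempty by Lemma~\ref{finite}, since supports are infinite. Let $x_i\to x$ in $\Lambda\setminus\Pi^u(x)$, take walls in $\Lambda$ through the $x_i$, and let $\sigma$ be a limit. For each $n$, the plaques of $f^{-n}x_i$ and $f^{-n}x$ are eventually different. So $|\sigma|\subset\Lambda'$. Thus $\Lambda'$ is saturated, and $\Lambda'=\Lambda$.
\end{proof}

Now let $x\in\Lambda$, and take $r$ so small that $B\setminus\{x\}$ contains no singular point. A type, considered up to scalar multiples, is \emph{active} at $x$ if it is the type of walls in $\Lambda$ through points of $\Lambda\setminus\Pi^u(x)$ tending to $x$. Fix an active type $\tau$. The point $t\in C$ of such a wall is regular, and every color taken on $C\setminus\{t\}$ is adjacent to $t$ because $C$ is connected. So $\tau$ has two values, which we normalize to be $0$ and $1$.

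Choose $\delta_1<\delta$ so that a stable and an unstable plaque of $B$ that both meet $\bar B(x,\delta_1)$ can intersect only in $B(x,\delta/2)$. Let $T^*$ be the set of $t\in C$ whose unstable plaque meets $\bar B(x,\delta_1)$ and carries a wall of type $\tau$. For $t\in T^*$ let $\chi_t$ be the coloring of such a wall that equals $\tau$ on $E$, and let $\Sigma_t\ni t$ be its support. By Lemma~\ref{sheet}, on $B(x,\delta)$ the function $\chi_t$ is determined by $t$ and has values $0$ and $1$. By Lemma~\ref{limit}, $T^*$ is compact and contains $x$, and $\chi_t$ and $\Sigma_t$ depend continuously on $t$ in $B(x,\delta)$.

If $t\in T^*\cap\Lambda$, then $\Sigma_t\cap B(x,\delta)\subset\Lambda$. For $t=x$ this holds by passage to the limit. For $t\ne x$ all points of $\Sigma_t$ are regular, so $\Lambda\cap\Sigma_t$ is clopen in $\Sigma_t$ and Lemma~\ref{sheet}(3) applies.

For distinct $t,t'\in T^*$, write $t<t'$ if $\chi_t(t')=1$. A point is \emph{strictly between} $t$ and $t'$ if $\chi_t=1$ and $\chi_{t'}=0$ there. The \emph{slab} $S(t,t')$ is the set of points of $\bar B(x,\delta_1)$ that are strictly between $t$ and $t'$ or lie on $\Sigma_t\cup\Sigma_{t'}$.

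\begin{lemma}\label{order}
\begin{enumerate}
\item The relation $<$ is a linear order inducing the topology of $T^*$, and $\chi_t\ge\chi_{t'}$ on $B(x,\delta)$ if $t<t'$.
\item For $y\in S(t,t')$ and $s\in T^*$, the continuum $C(y)$ meets $\Sigma_s$ in one point $h_s(y)$, which is continuous in $(s,y)$. As $t,t'\to s$, the slab $S(t,t')$ accumulates only on $\Sigma_s$.
\item A wall through a point $w\in\bar B(x,\delta_1)$ strictly between $t$ and $t'$ has type $\tau$, and $w\in\Sigma_s$ for some $s$ with $t<s<t'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\gamma^0,\gamma^1\subset C$ be continua from $t$ to $E$ with $\chi_t$-colors $0$ and $1$. Their union meets $\Sigma_{t'}$, necessarily at $t'$, and $\chi_{t'}$ is constant on the one that misses $t'$. So $\chi_t(t')=1$ if and only if $\chi_{t'}(t)=0$. Let $t<t'$. By Lemma~\ref{sheet}(3), within $B(x,\delta)$ we have $\chi_t=1$ on $\Sigma_{t'}$ and $\chi_{t'}=0$ on $\Sigma_t$. So the open set $\{\chi_t=0,\ \chi_{t'}=1\}$ has no frontier in $B(x,\delta)$, and is empty there. This gives the inequality, and transitivity follows. The relation is open by continuity of $\chi_t$, so by compactness it induces the topology.

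(2) Since $\chi_t=\chi_{t'}$ on $E$, the continuum $C(y)$ meets $\Sigma_t\cup\Sigma_{t'}$, at a point of $B(x,\delta)$. By Lemma~\ref{cross} it then meets both colors of $E$, so it meets $\Sigma_s$. The point is unique, and the rest follows from continuity of $\chi_s$ and $\Sigma_s$.

(3) The plaque of $w$ is not that of $t$, since otherwise $w=h_t(w)$; nor is it that of $t'$. Let the sheet through $w$ meet $C$ at $s$. By Lemma~\ref{sheet}(3), $s$ is strictly between $t$ and $t'$. The sets $\{t\}\cup(C\cap\{\chi_t=0\})$ and $\{t'\}\cup(C\cap\{\chi_{t'}=1\})$ are connected and miss $s$. The first meets every $E_j$ with $\tau=0$, and the second every $E_j$ with $\tau=1$. So the type of the wall is a multiple of $\tau$.
\end{proof}

Thus $T^*$ embeds in $\mathbb R$ as an ordered space. Moreover, \emph{$T^*\cap\Lambda$ has no isolated points near $x$}. The point $x$ is not isolated because $\tau$ is active. If $t\ne x$, Lemma~\ref{perfect} gives walls in $\Lambda$, on other plaques, converging to a wall through $t$. As $t$ is regular, they eventually have type $\tau$.

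The next proof follows Wilder's converse to the Jordan--Brouwer theorem \cite{Wi}.

\begin{lemma}\label{surface}
$\Sigma_x$ is a surface near $x$.
\end{lemma}

\begin{proof}
Choose $s\in T^*\cap B(x,\delta_1)$ that is a limit of points of $T^*$ from both sides. The maps $h_x$ and $h_s$ identify neighborhoods of $s$ in $\Sigma_s$ and of $x$ in $\Sigma_x$. So it suffices to treat $\Sigma_s$ near a point $y\in\Sigma_s\cap B(x,\delta_1)$. Such a point is interior to a slab. Given a small open ball $V$ about $y$, choose a smaller one $V'$, in this slab, with $h_t(V')\subset V$ for all $t$ near $s$.

Let $K\subset V'\cap\{\chi_s=1\}$ be compact. Choose $t>s$ so close to $s$ that $\chi_t=1$ on $K$. Define a map on $V'$ to be the identity where $\chi_t=1$, and $h_t$ elsewhere. It is continuous, fixes $K$, and has values in $V\cap\{\chi_s=1\}$. So $K$ is contractible in $V\cap\{\chi_s=1\}$. The same holds for the color $0$.

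Hence the direct limit, over $V$, of $H_j^{BM}(V\cap\Sigma_s)=H^{3-j}(V,V\setminus\Sigma_s)$ is $\F$ for $j=2$, generated by $\chi_s$, and is zero otherwise. So $\Sigma_s$ is a homology 2-manifold near $y$. A second countable homology 2-manifold is a surface \cite[V.16.32]{Br}.
\end{proof}

Let $D$ be a small closed disk neighborhood of $x$ in $\Sigma_x$. Choose $t_0\le x\le t_1$ as follows. If $x$ is not a limit of $T^*\cap\Lambda$ from below, let $t_0=x$. Otherwise let $t_0$ be a two-sided limit point of $T^*\cap\Lambda$ close to $x$. Choose $t_1$ likewise. Then $T=[t_0,t_1]\cap\Lambda$ is perfect. The \emph{box} at $(x,\tau)$ is
\[N=\{y\in S(t_0,t_1): h_x(y)\in D\}.\]
For $t_0,t_1$ close to $x$ it is a compact subset of $B(x,\delta_1)$, by Lemma~\ref{order}(2). Let $N^\circ$ be the open set of points of $N$ that are strictly between $t_0$ and $t_1$ and lie over $\Int D$. The map $(s,y)\mapsto h_s(y)$ gives identifications
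\[\cU\cap N=[t_0,t_1]\times D,\qquad \Lambda\cap N=T\times D,\]
where $[t_0,t_1]$ is the interval in $T^*$. The unstable plaque of $s$ meets $N$ exactly in $\{s\}\times D$. By Lemma~\ref{order}(3), $x$ is regular if $t_0<x<t_1$.

\begin{prop}\label{lam}
Near $x$, the set $\Lambda$ is the union of the sets $T\times D$ belonging to the active types, and any two of these meet only in $x$. If $x$ is regular, there is exactly one active type.
\end{prop}

\begin{proof}
A point of $\Lambda\setminus\Pi^u(x)$ close to $x$ lies on a wall in $\Lambda$ of active type, and so in one of these sets. The other points are limits of such points, by Lemma~\ref{perfect}. Walls through a regular point of $C$ have proportional types. This proves the last assertion, and shows that the sets for different types $\tau,\tau'$ can meet only in $\Pi^u(x)$.

Suppose their disks $D,D'$ share a point other than $x$. The punctured disks are connected and consist of regular points, so each lies in the support of the other sheet. A linear combination of the two sheets then vanishes on a punctured neighborhood of $x$, and hence near $x$. So $\tau$ and $\tau'$ are proportional.
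\end{proof}

Let $\hat\Lambda$ be obtained from $\Lambda$ by replacing each singular point by one point for each active type. It is a compact lamination with charts $T\times D$, and $f$ lifts to it. A compact connected subset of a leaf of $\hat\Lambda$ is carried by large backward iterates into a single disk $\{t\}\times D$. So the leaves are simply connected and noncompact: \emph{they are planes}.

\section{Gaps and the decomposition of $\hat\Lambda$}

A point $(t,y)$ of $\hat\Lambda$ has two sides, the colors of $\chi_t$. A side is \emph{free} if $\hat\Lambda$ does not accumulate on the point from that side. As $T$ is perfect, at most one side is free. Having a free side is a property of the leaf, and such leaves are \emph{boundary leaves}. Points of the other leaves are regular.

A \emph{gap} is a continuum $G$ in a stable leaf with the following properties. It meets $\Lambda$ in exactly two points, its \emph{ends}, which are regular points of boundary leaves. It is open in the stable leaf except at the ends. Near each end it consists of that end and the part of the stable plaque on the free side. The iterates of a gap are gaps. The intersection of two gaps is clopen in each, so distinct gaps are disjoint.

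Let $t<t'$ be consecutive points of $T$ in a box, and let $y\in D$. Then
\[G=\{w\in S(t,t'):h_x(w)=y\}\]
is a gap with ends $(t,y)$ and $(t',y)$. Only connectedness needs comment. The set $G$ is compact and lies in the continuum $C(y)$, where its frontier consists of the two ends. So each component of $G$ contains an end. The continuum of color $1$ that Lemma~\ref{cross} provides at $(t,y)$ starts in $G$, and can leave $G$ only through $(t',y)$. So the two ends lie in one component. By Lemma~\ref{order}(2), for each $\eta>0$ all but finitely many pairs $t<t'$ give only gaps of diameter less than $\eta$.

Fix finitely many boxes whose charts have interiors covering $\hat\Lambda$. If the center $x$ of one of these boxes is an endpoint of its $T$, call $\{x\}\times D$ an \emph{exceptional disk}. Any point of $\hat\Lambda$ off the exceptional disks lies in some $N^\circ$. If it is on a boundary leaf, it is the end of a gap of that box.

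\begin{lemma}\label{bdry}
There are finitely many boundary leaves. Each contains exactly one periodic point, and its other points are exactly the ends of gaps in it. The diameters of the gaps tend to zero at infinity in the leaf.
\end{lemma}

\begin{proof}
Let $\xi$ lie on a boundary leaf $\ell$. If $f^{-n}\xi$ were off the exceptional disks for all large $n$, then $\xi$ would be the end of a gap whose two ends stay $\eps$-close for all time. So infinitely many $f^{-n}\xi$ lie on one exceptional disk. Hence there are finitely many boundary leaves, and $f^m\ell=\ell$ for some $m>0$. The points $f^{-n}\xi$ and $f^{-n-m}\xi$ approach each other in their leaf, so that disk contains a fixed point of $f^m$. Therefore $\ell$ contains one, say $p$.

Under $f^{-m}$, compact subsets of $\ell$ shrink to $p$. So the forward orbit of any other point of $\ell$ eventually avoids the exceptional disks, and the point is the end of a gap. If $p$ were the end of a gap, the two ends would be distinct asymptotic periodic points, which is impossible. The last assertion follows from the statement about gaps in a box.
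\end{proof}

For an end $\xi$ of a gap $G(\xi)$, let $o(\xi)$ be the other end. This involution commutes with $f$. In a box it is $(t,y)\mapsto(t',y)$, so by equivariance it is continuous along leaves. As $\ell\setminus\{p\}$ is connected, $o$ maps it homeomorphically onto $\ell'\setminus\{p'\}$ for some boundary leaf $\ell'$. Points near $p$ are large backward iterates of points in a compact subset of $\ell\setminus\{p\}$. So setting $o(p)=p'$ extends $o$ to a homeomorphism $\ell\to\ell'$.

\begin{lemma}\label{orient}
Orient each disk $\{t\}\times D$ of a box as the boundary of $\{\chi_t=1\}$. Then the maps $h_{t'}$ preserve these orientations. Moreover $\ell'\ne\ell$.
\end{lemma}

\begin{proof}
The region between two of the disks, over $\Int D$, is an integral Borel--Moore homology between them, and $h_x$ is proper on it. So the two disks have the same image in $H_2^{BM}(\Int D;\Z)$. This is the first assertion.

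The free sides at the two ends of a gap have colors $1$ and $0$. So $o$ reverses the orientations that the boundary leaves receive from their free sides. If $\ell'=\ell$, then $o$ is an orientation reversing involution of the plane with just one fixed point. But such an involution is conjugate to a reflection.
\end{proof}

Let $Z$ be the quotient of $\hat\Lambda$ by $\xi\sim o(\xi)$, with induced homeomorphism $g$. Let $P_Z$ be the finite set of images of the periodic points of boundary leaves.

\begin{prop}\label{zip}
$\Lambda$ is derived from Anosov, with model $Z$.
\end{prop}

\begin{proof}
The relation is closed by Lemma~\ref{bdry} and the continuity of $o$, so $Z$ is compact and metrizable. Identifying consecutive points of $T$ gives an interval. So $Z$ has a chart (interval)${}\times D$ at the image of any point off the boundary leaves. At the image of $\xi$ and $o(\xi)$, take boxes at these two points with disks $D$ and $o(D)$. They give two half charts, which are glued along $D$. Thus $Z$ is a closed 3-manifold with a horizontal foliation by surfaces and a transverse vertical foliation by curves, both invariant under $g$. By Lemma~\ref{orient}, the horizontal leaves are planes. The same lemma shows that $Z$ is orientable, since exchanging the two colors reverses both the order of $T$ and the orientation of $D$.

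A vertical arc of a chart comes from at most two stable plaques, and a horizontal disk from an unstable plaque. A subset of $\hat\Lambda$ with small image in $\Lambda$ is a union of boundedly many small sets, and arcs and disks are connected. So vertical arcs shrink uniformly under $g$, and horizontal disks under $g^{-1}$.

For close $z,w\in Z$, let $[z,w]$ be the intersection of the vertical arc through $z$ with the horizontal disk through $w$. If the orbits of $z$ and $w$ stay close for all time, then $g^n[z,w]=[g^nz,g^nw]$ for all $n$. Uniform shrinking then gives $z=[z,w]=w$. So $g$ is expansive and has canonical coordinates, and hence has the shadowing property \cite{Om}.

A closed orientable 3-manifold with a $C^0$ foliation by planes is $\T^3$ (\cite{Ga}, \cite{Li}; see also \cite{V3} for the present situation). An expansive homeomorphism of a torus with the shadowing property is conjugate to a hyperbolic automorphism \cite{Hi2}. Apply these two theorems to each component of $Z$ and a power of $g$. The horizontal leaves are the unstable sets, so the unstable direction has dimension two.
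\end{proof}

Let $O(\Lambda)$ be the union of all gaps and all leaves that are not boundary leaves. It is invariant, and each of its points lies in the stable leaf of a point of $\Lambda$. Let $\zeta:O(\Lambda)\to Z\setminus P_Z$ be the equivariant map that collapses each gap to the class of its ends.

\begin{lemma}\label{basin}
$O(\Lambda)$ is open, and $\zeta$ is continuous and proper. If there is no boundary leaf, then $\Lambda=M=Z$. Otherwise every component of $Z$ meets $P_Z$, and the sets $T$ are totally disconnected.
\end{lemma}

\begin{proof}
A point of $N^\circ$ lies either on a disk $\{t\}\times D$ with $t\in T\setminus\{t_0,t_1\}$, or strictly between consecutive points of $T$. So $N^\circ\subset O(\Lambda)$. By the proof of Lemma~\ref{bdry}, each point of $O(\Lambda)$ has a forward iterate in some $N^\circ$. So $O(\Lambda)$ is open. The set $N^\circ$ is the full $\zeta$-preimage of an open chart of $Z$. Over this chart $\zeta$ is continuous by Lemma~\ref{order}, and proper because $N$ is compact. The iterates of these charts cover $Z\setminus P_Z$.

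If a component of $Z$ misses $P_Z$, its preimage is compact and open, so it is $M$. Then there is no boundary leaf, since the periodic point of such a leaf is not in $O(\Lambda)$. Otherwise the images of the boundary leaves are dense in each torus, so no $T$ contains an interval.
\end{proof}

\section{Isolated planes}

Gaps may contain further points of $\cU$. We show that these lie on finitely many planes.

\begin{lemma}\label{isolated}
Let $\ell$ be a boundary leaf of a minimal set, with periodic point $p$. Then each set $I(\xi)=G(\xi)\cap\cU$, $\xi\in\ell\setminus\{p\}$, is finite. There are finitely many continuous maps $e:\ell\to\cU$, each into an unstable leaf and each commuting with a power of $f$, whose values at each $\xi\ne p$ list the points of $I(\xi)$.
\end{lemma}

\begin{proof}
Let $f^m\ell=\ell$. In a box, the sets $I(\xi)$ form a product $[t,t']\times D$. By equivariance they form a bundle over $\ell\setminus\{p\}$, with a parallel transport along unstable leaves. The fibers are linearly ordered: $w<w'$ when $w$ is $\xi$, or separates $\xi$ from $w'$ in $G(\xi)$. This is the order seen in a box, and it is preserved by transport and by $f^m$.

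Fix $\xi_0$, a path from $\xi_0$ to $f^{-m}\xi_0$ in $\ell\setminus\{p\}$, and put $I=I(\xi_0)$. Transport along the path, followed by $f^m$, is an increasing homeomorphism $\theta$ of $I$. The points $w$ and $f^{-m}\theta w$ are joined by a path in an unstable leaf, and these paths form a compact family. By \cite{Fa}, $A$ has a compatible metric in which local unstable sets shrink exponentially under $f^{-1}$. Summing a geometric series, we see that the points
\[a_j(w)=f^{-mj}\theta^jw\]
converge uniformly to a continuous map $a$ with $f^ma=a\theta$. We also get a $j$ with $a(w)\in W^u_{\eps/3}(a_j(w))$ for all $w$.

Suppose $I$ is infinite. As $\theta$ is increasing, there are points $w\ne w'$ whose backward $\theta$-orbits stay as close as we please. Indeed, we can take two close fixed points, or a fixed point and a nearby point whose backward orbit converges to it. Then the backward $f$-orbits of $a(w)$ and $a(w')$ stay close, so those of $a_j(w)$ and $a_j(w')$ stay within $\eps$. But $a_j(w)$ and $a_j(w')$ are distinct, arbitrarily close points of one gap, so their forward orbits also stay within $\eps$. This contradicts expansiveness.

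So $I$ is finite. Being increasing, both $\theta$ and the monodromy of the bundle are the identity. Each $w\in I$ therefore gives a section $e$ over $\ell\setminus\{p\}$ commuting with $f^m$. It extends continuously by $e(p)=a(w)$, since $f^{-m}$ shrinks compact subsets of $L^u(a(w))$ to this fixed point.
\end{proof}

When $w$ is not an end of the gap, we call $e(\ell)$ an \emph{isolated plane} of $\Lambda$. Near its points other than $e(p)$, the set $\cU$ lies in a single plaque. Let $\Lambda^+$ be the union of $\Lambda$ and its isolated planes. It is compact, because gaps shrink at infinity. It consists of $\cU\cap O(\Lambda)$ and finitely many periodic points.

\begin{prop}\label{structure}
There are finitely many minimal sets $\Lambda$, the sets $O(\Lambda)$ are pairwise disjoint, and $\cU=\bigcup\Lambda^+$. If $\Lambda'\ne\Lambda$, then $\Lambda'\cap O(\Lambda)=\emptyset$.
\end{prop}

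\begin{proof}
For any wall $\sigma$, the set $|\sigma|\cap O(\Lambda)$ is clopen in $|\sigma|$ once a finite set is removed. So the part of $\sigma$ in $O(\Lambda)$ is a cycle on the whole leaf, and so is the remaining part.

Let $\Lambda'$ be a minimal set meeting $O(\Lambda)$. By Lemma~\ref{perfect} it contains no point of $O(\Lambda)\setminus\Lambda$. So the part in $O(\Lambda)$ of a suitable wall in $\Lambda'$ is a wall in $\Lambda\cap\Lambda'$, and $\Lambda'=\Lambda$ by minimality. For $\Lambda'\ne\Lambda$, a gap of one set therefore misses the ends of the gaps of the other. Two such gaps meet in a set clopen in both, so they are disjoint. Hence $O(\Lambda)\cap O(\Lambda')=\emptyset$.

If there were infinitely many minimal sets, their upper limit would contain a minimal set $\Lambda$, and infinitely many of them would meet $O(\Lambda)$. This is impossible.

Finally, suppose a wall is not contained in $\bigcup\Lambda^+$. Removing its parts in the sets $O(\Lambda)$ leaves a wall. The closure of the orbit of this wall misses all the open invariant sets $O(\Lambda)$, yet it contains a minimal set. This is a contradiction.
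\end{proof}

\section{Smith theory outside the basins}

From now on $f$ is expansive on all of $M$, so the preceding sections apply to $f^{-1}$ as well. Let $\cS$ be the union of the supports of the stable walls. Let $O$ and $O^-$ be the unions of the sets $O(\Lambda)$ for $f$ and for $f^{-1}$. Put
\[X=M\setminus O,\qquad P=(\cU\setminus O)\cup(\cS\setminus O^-).\]
The set $P$ is finite and invariant. We shall show that $X$ has the same second cohomology as $\cS$. Call a locally compact space \emph{acyclic} if $H^*_c$ vanishes in all degrees, including degree zero.

\begin{lemma}\label{smith}
Let $h$ be an expansive homeomorphism of a finite-dimensional compact metric space, and let $V$ be an open subset. If $L\cap V$ is acyclic in the leaf topology for every stable leaf $L$, then $V$ is acyclic.
\end{lemma}

\begin{proof}
Recall that $\nu=|\F|$, and let $\eta$ be less than an expansiveness constant. Let $R_n\subset V^\nu$ consist of the tuples with
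\[\sup_{j\ge n}d(h^jx_a,h^jx_b)<\eta\quad\text{for all }a,b.\]
These suprema are continuous on the compact set where the suprema over $j\ge n+1$ are at most $\eta$, because local stable sets shrink uniformly. So $R_n$ is locally compact and open in $R_{n+1}$. The increasing union $R$, with the inductive limit topology, is thus locally compact, second countable and finite-dimensional. It is the set of tuples in $V$ that lie in a common stable leaf.

The fibers of the first projection $R\to V$ are the spaces $(L\cap V)^{\nu-1}$, which are acyclic by the K\"unneth formula. By the Leray spectral sequence with compact supports, $R$ is acyclic. The group $\Z/\nu$ acts on $R$ by cyclic permutation, with fixed set the diagonal copy of $V$. Smith's inequality \cite[\S II.19]{Br} gives $\dim H^*_c(V)\le\dim H^*_c(R)=0$.
\end{proof}

The next lemma shows that first cohomology in a stable leaf is always detected by an unstable wall. Say that a subset $Y$ of a stable leaf \emph{crosses} a wall if, for some $y\in Y$, the coloring of the wall takes two values on every neighborhood of $y$ in $Y$.

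\begin{lemma}\label{dual}
Let $Y$ be a closed subset of a stable leaf $L$. If the restriction $H^1_c(L)\to H^1_c(Y)$ is not zero, then $Y$ crosses an unstable wall.
\end{lemma}

\begin{proof}
Let $\beta\in H^1_c(L)$ restrict nontrivially. After applying a power of $f$, we may assume that $\beta$ comes from $H_c^1(\Pi^s(x)\cap\Int K)$, where $x\in L$ and $K=\bar B(x,\rho/2)$. The compact sets
\[Q_n=\{y\in\bar B(x,\rho):d(f^jx,f^jy)\le\eps\text{ for }0\le j\le n\}\]
decrease to the stable plaque of $x$ in $\bar B(x,\rho)$. By continuity of \v Cech cohomology, $\beta$ comes from a class $\tilde\beta\in H^1(Q_{n_0},Q_{n_0}\setminus\Int K)$ for some $n_0$. For $n\ge n_0$ put
\[B_n=B(f^nx),\quad V_n=B_n\cap f^n(Q_n\cap B(x)),\quad K_n=B_n\cap f^n(Q_n\cap K).\]
By \eqref{ends}, $V_n$ is open. The set $K_n\subset V_n$ is closed in $B_n$. So $\tilde\beta$ gives a class in $H^1(V_n,V_n\setminus K_n)=H^1(B_n,B_n\setminus K_n)$, represented by a locally constant function $\chi_n$ on $B_n\setminus K_n$.

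For large $n$ we have $V_n\cap\Pi^s(f^nx)=f^n\Pi^s(x)$. Thus $K_n\cap\Pi^s(f^nx)$ is a compact set close to $f^nx$, and the image of $\beta$ under $f^n$ is the coboundary of the restriction of $\chi_n$ to $\Pi^s(f^nx)\setminus K_n$.

Let $Y_n$ be the compact part of $f^nY\cap\Pi^s(f^nx)$ within distance $\rho/2$ of $f^nx$. Some component $\Gamma_n$ of $Y_n$ contains points $a_n,b_n$ at distance exactly $\rho/2$ from $f^nx$ with $\chi_n(a_n)\ne\chi_n(b_n)$. For if not, the values of $\chi_n$ on this sphere would extend to a locally constant function on $Y_n$. Then $\chi_n$ would agree, off a compact set, with a locally constant function on $f^nY\cap\Pi^s(f^nx)$, and $\beta$ would vanish on $Y$.

Choose $n_i\to\infty$ with $f^{n_i}x\to z$, $a_{n_i}\to a$ and $b_{n_i}\to b$. Points of $K_n$ follow $f^nx$ within $\eps$ for $n$ backward steps. So for each $j\ge0$, the sets $K_{n_i-j}$ accumulate in $B(f^{-j}z)$ only on $\Pi^u(f^{-j}z)$. As in Lemma~\ref{limit}, we may assume that the $\chi_{n_i-j}$ converge off these plaques, for all $j$. The limits agree on overlaps, since all come from $\tilde\beta$, and so they define a cycle on $L^u(z)$.

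The points $a,b$ lie in $\Pi^s(z)\setminus\{z\}$, hence off $\Pi^u(z)$, and they have different limit colors. So the cycle is a wall. For large $i$ its coloring differs at $a_{n_i}$ and $b_{n_i}$. The continuum $\Gamma_{n_i}$ meets the support in a single point, so it crosses the wall there. Now apply $f^{-n_i}$.
\end{proof}

\begin{lemma}\label{disjoint}
$\cS\subset X$. In particular $\cS\cap\cU\subset P$.
\end{lemma}

\begin{proof}
Suppose the support of a stable wall meets a gap of $f$ away from its ends. The part of the wall in the gap is then a stable wall with compact support. Its forward iterates have arbitrarily small support, contrary to Lemma~\ref{cross} for $f^{-1}$. So if the support of a stable wall meets $O$, then some iterate of it meets a set $N^\circ$, and lies locally in $T\times\{y\}$. But a set of dimension at most one cannot separate a ball.
\end{proof}

We must cut $X$ at the finitely many points $p\in X\cap\cU$. The joint coloring by all walls through $p$ has finitely many values adjacent to $p$. We call the corresponding regions $Q$ the \emph{sectors} at $p$. Near $p$ they partition $X\setminus\{p\}$ into clopen sets. Let $\hat X$ be the compact space obtained by replacing $p$ by one point $p_Q$ for each sector in which $X$ accumulates at $p$. Let $\hat\cS$ be the closure of $\cS\setminus P$ in $\hat X$.

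The induced homeomorphism $\hat f$ of $\hat X$ is expansive. Two points whose images in $X$ are very close are either very close in $\hat X$ or a definite distance apart. By uniform continuity, one iterate cannot lead from the first case to the second. So each stable leaf of $\hat f$ is a clopen subset of the preimage of a stable leaf of $f$, with the same topology.

\begin{lemma}\label{acyclic}
For every stable leaf $Y$ of $\hat f$, the set $Y\setminus\hat\cS$ is acyclic.
\end{lemma}

\begin{proof}
\emph{Step 1: description of $Y$.} Let $L$ be the stable leaf of $f$ under $Y$. If $L$ misses $\cU$, it misses $O$, and $Y$ is a clopen subset of $L$. If $L$ meets $\cU$, then its points have $\omega$-limit set in $X\cap\cU$. So $L=L^s(p)$ for some $p\in X\cap\cU$.

In this second case choose $m$ so that $f^m$ fixes $p$ and its sectors. Then $L\setminus\{p\}$ is partitioned into the clopen sets $L_Q$ of points whose $f^m$-orbits converge to $p$ within $Q$. Each $L_Q$ is nonempty by Lemma~\ref{cross}. Suppose $L_Q$ meets $O$. Since gaps are connected, $L_Q$ then contains a point of a minimal set, and late iterates of this point lie in a box centered at $p$. So $Q$ is on the side of a boundary leaf through $p$ that is not free. Near $p$ this side lies in $N^\circ\subset O$, so there is no point $p_Q$. Therefore $Y=L_Q\cup\{p\}$ for some $Q$ with $L_Q\subset X$.

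\emph{Step 2: $H^0_c(Y)=0$.} By Lemma~\ref{continua}, no stable leaf of $f$ has a nonempty compact open subset. This settles the first case. For the second, and for later use, let $p$ be any fixed point of $f^m$, and let $Y'$ be a nonempty clopen $f^m$-invariant subset of $L^s(p)\setminus\{p\}$. We claim that
\begin{equation}\label{h0}
H^0_c(Y'\cup\{p\})=0.
\end{equation}
A nonempty compact open subset $K$ of $Y'\cup\{p\}$ must contain $p$. Each $K\setminus f^{mn}K$ is then compact and open in $L^s(p)$, hence empty. So $K=\{p\}$. This is impossible, since $Y'$ accumulates at $p$.

\emph{Step 3: $H^1_c(Y)=0$.} The restriction $H^1_c(L)\to H^1_c(Y)$ is onto. In the first case this holds because $Y$ is clopen. In the second, the surjection $H^1_c(L_Q)\to H^1_c(Y)$ factors through it. Now $Y$ crosses no unstable wall, since it meets $\cU$ at most in $p$, and near $p$ it lies in one sector. So Lemma~\ref{dual} applies.

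\emph{Step 4: $Y\cap\hat\cS$ is clopen in $Y$.} It is closed. A point of $\cS\setminus P$ has an iterate in a set $N^\circ$ for $f^{-1}$, so $\cS$ contains a neighborhood of it in its stable leaf. It remains to consider a point $\hat p\in Y\cap\hat\cS$ over some $p\in P$. Then $Y$ is the stable leaf of the periodic point $\hat p$, and $Y\setminus\{\hat p\}$ is the union of the clopen sets $Y'$, the part in $\cS$, and $Y''$, the rest. Both are invariant under a power of $\hat f$.

We check that $Y'\ne\emptyset$. This is clear if $p\notin\cU$. If $\hat p=p_Q$, take stable walls through points of $Q\cap\cS\setminus P$ tending to $p$. We may assume that these points are off $\Pi^s(p)$. The corresponding sheets at $p$ then miss $\cU$, by Lemma~\ref{disjoint}. So near $p$ they lie in $Q$, by Lemma~\ref{sheet}(3). A limit is a stable wall through $p$ whose support, near $p$, lies in $Q\cup\{p\}$. Thus $Y'\ne\emptyset$.

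Suppose also $Y''\ne\emptyset$. By \eqref{h0}, the coboundary embeds $H^0(\hat p)=\F$ in each of $H^1_c(Y')$ and $H^1_c(Y'')$. The group $H^1_c(Y)$ is the quotient of their direct sum by one copy of $\F$, so it is not zero. This contradicts Step 3. Hence $Y\subset\hat\cS$.

\emph{Step 5.} By Steps 2--4, $Y\setminus\hat\cS$ has no cohomology in degrees $0$ and $1$. With the points of $P$ removed, it is clopen in $L\setminus P$. So a nonzero cycle on it would extend to a stable wall with support not contained in $\cS$. Hence $H^2_c(Y\setminus\hat\cS)=0$. The higher groups vanish because $\dim L\le2$.
\end{proof}

\begin{prop}\label{key}
The restriction $H^2(X)\to H^2(\cS)$ is an isomorphism. If $\cU=\emptyset$, then $\cS=M$.
\end{prop}

\begin{proof}
By Lemmas~\ref{smith} and~\ref{acyclic}, $\hat X\setminus\hat\cS$ is acyclic. So $H^*(\hat X)\to H^*(\hat\cS)$ is an isomorphism. In degree two this is the map $H^2_c(X\setminus P)\to H^2_c(\cS\setminus P)$, which is also the map $H^2(X)\to H^2(\cS)$. If $\cU=\emptyset$, then $\hat X=M$ and $\hat\cS=\cS$. So $H^3(\cS)\ne0$, and $\cS=M$.
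\end{proof}

\section{The prime decomposition and proofs of the main theorems}

We use the following facts about a closed orientable irreducible 3-manifold other than $S^3$; see \cite{AFW}. Its $\pi_2$ vanishes. Its fundamental group is nontrivial and residually finite. If that group is infinite it is torsion free, and if it is $\Z^3$ the manifold is $\T^3$.

\begin{prop}\label{summands}
Let $f$ be expansive and not conjugate to a hyperbolic automorphism of $\T^3$. Then $\cU$ and $\cS$ are nonempty. Let $Z_1,\dots,Z_k$ be the components of the models of all their minimal sets. These correspond to $k$ distinct $\T^3$ summands of $M$, and every other irreducible summand $M_0$ has $H_1(M_0;\F)=0$.
\end{prop}

\begin{proof}
By Lemma~\ref{basin}, every minimal set has boundary leaves. So $\cU\ne M$ and $\cS\ne M$, by Lemma~\ref{isolated}. By Proposition~\ref{key}, applied to $f$ and $f^{-1}$, both sets are nonempty.

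\emph{Comparing the models with $M$.} Let $\Lambda$ be a minimal set of $\cU$, with model $Z$. Since $\zeta$ is proper, it extends to a continuous map $\kappa_\Lambda:M\to Z/P_Z$ that sends $M\setminus O(\Lambda)$ to the base point. By Proposition~\ref{structure} and Lemma~\ref{disjoint}, $\kappa_\Lambda$ is constant on $\cS$ and on every other minimal set of $\cU$.

Next we map the models into $M$. Fix a small $\eta>0$. At each point of each $P_Z$ take a closed round disk in its linear unstable plane, and let $\Delta$ be the union of these disks. Take them so large that all gaps not lying over the open disks have diameter less than $\eta$. For each such gap $G$, collapse $G\cap\cU$ to a point. This decomposition of $\cU$ is upper semi-continuous; let $W$ be the quotient.

By Lemma~\ref{isolated} and Proposition~\ref{structure}, $W$ is obtained by identifying finitely many points in the following complex $W'$. Split the tori open along the disks of $\Delta$, and attach one more disk along the rim for each isolated plane. The inclusion of $Z_i\setminus\Delta$ in its component of $W'$ is an isomorphism on fundamental groups, and $\pi_1(Z_i\setminus\Delta)=\Z^3$.

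The fibers of $\cU\to W$ are small and $M$ is a compact ANR. So a partition of unity gives a map $b:W\to M$ whose composition with $\cU\to W$ is close to the inclusion, and hence homotopic to it. For $y\in O$ with $\zeta(y)\notin\Delta$, the point $b\zeta(y)$ is close to $y$. Make the same constructions for $\cS$. We obtain maps $b_i:Z_i\setminus\Delta\to M$ for all $i$.

\emph{The tori.} The maps $\kappa_\Lambda$ do not depend on $\eta$. If $\eta$ is small, $\kappa_\Lambda b_i$ is therefore homotopic to the natural map when $Z_i$ belongs to $\Lambda$, and to a constant otherwise. The group $\pi_1(Z/P_Z)$ is the free product of the groups of the components of $Z$ and a free group. So there are homomorphisms $r_i:\pi_1(M)\to\Z^3$ such that $r_ib_{i*}$ is an isomorphism and $r_ib_{j*}=0$ for $j\ne i$.

By the Kurosh theorem, the image of $b_{i*}$ is conjugate into the group of an irreducible summand $M_i$. It has finite index there, since $M_i$ is aspherical and $H_3(\Z^3)\ne0$. The kernel of $r_i$ on $\pi_1(M_i)$ is thus finite, and so trivial. Hence the image is all of $\pi_1(M_i)$, up to conjugacy, and $M_i=\T^3$. The $M_i$ are distinct summands because $r_ib_{j*}=0$.

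\emph{The other summands.} Let $M_0$ be another irreducible summand. Let $\psi:M\to M_0$ be the degree one map that pinches the remaining summands. Each $\psi b_i$ is trivial on $\pi_1$. Suppose $H_1(M_0;\F)\ne0$. Take a nonzero $\varphi_0\in H^2(M_0)$, and put $\varphi=\psi^*\varphi_0$.

Consider the spaces $W'$ and $W$ built from $\cS$. The map $W'\to W\to M\to M_0$ is trivial on fundamental groups. So it lifts to the universal cover of $M_0$, which is 2-connected. Since $H^2(W)=H^2(W')$, we get $b^*\varphi=0$, and so $\varphi$ vanishes on $\cS$. By Proposition~\ref{key}, $\varphi$ vanishes on $X$. It therefore comes from $H^2_c(O)$, and its Poincar\'e dual lies in the image $H$ of $H_1(O;\F)$ in $H_1(M;\F)$.

The subspace $H$ is $f$-invariant, and is spanned by cycles in a compact set $K\subset O$. The set $\zeta(K)$ is compact and misses the centers of the disks of $\Delta$, and these disks shrink to their centers under $g^{-1}$. So $\zeta(f^nK)$ misses $\Delta$ for large $n$. On $f^nK$ the inclusion is then homotopic to $b\zeta$. Thus $H=f^n_*H$ lies in the span of the images of the $b_{i*}$, and $\psi_*H=0$. But $\psi$ has degree one, so it sends the dual of $\varphi$ to the dual of $\varphi_0$, which is not zero. This is a contradiction.
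\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Example~\ref{ex} gives one implication. Conversely, let $f$ be expansive and $M\ne\T^3$. By Proposition~\ref{summands}, $M$ has at least two $\T^3$ summands. Suppose it has an irreducible summand $M_0$ other than $\T^3$ and $S^3$.

We claim that $M_0$ has a finite cover $M_0'\ne\T^3$ with $H_1(M_0';\Z/\nu)\ne0$ for some prime $\nu$. If $H_1(M_0;\Z)\ne0$, take $M_0'=M_0$. Otherwise choose a nontrivial finite quotient of $\pi_1(M_0)$ and a subgroup of prime order in it, and let $M_0'$ correspond to the preimage of that subgroup. If $M_0'$ were $\T^3$, then $\pi_1(M_0)$ would be a three-dimensional Bieberbach group. Such groups are solvable, contrary to $H_1(M_0;\Z)=0$.

Pull this cover back by the pinching map. We get a finite connected cover $M'$ of $M$ with $M_0'$ as an irreducible summand. A power of $f$ lifts to an expansive homeomorphism of $M'$. This contradicts Proposition~\ref{summands} for $M'$ and $\F=\Z/\nu$. So all prime summands of $M$ are $\T^3$ or $S^1\times S^2$.
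\end{proof}

\begin{proof}[Proof of Theorem~\ref{attr}]
By the countable sum theorem, some unstable plaque has dimension two. A two-dimensional closed subset of an open set in $\mathbb R^3$ separates some open ball \cite{Al}. So there is a nonzero cycle $\sigma$ on an open subset of an unstable leaf. Take $y\in|\sigma|$. Lemma~\ref{limit} applies to the cycles $f^n\sigma$ and a convergent subsequence of the points $f^ny$, and produces a wall. So $A$ contains a minimal set $\Lambda$.

A forward orbit whose limit set is $A$ enters the open set $O(\Lambda)$, and therefore converges to $\Lambda$. Hence $A=\Lambda$, which is derived from Anosov by Proposition~\ref{zip}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dyn}]
Take $\F=\Z/2$ and the minimal sets of $\cU$ and $\cS$. The first assertion follows from Propositions~\ref{zip} and~\ref{summands}, since $H_1(\T^3;\F)\ne0$.

Let $A$ be a transitive attractor. It is a union of unstable leaves. If it meets $\cU$, it contains a wall, and it is a minimal set of $\cU$ as in the preceding proof. Suppose that $A\cap\cU=\emptyset$.

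Then $A$ also misses $O^-$. Otherwise a point of $A$ with dense backward orbit lies in $O^-$, so $A$ lies in a minimal set of $\cS$ and meets the set $N^\circ$ of one of its boxes. By Lemma~\ref{continua} for $f^{-1}$, the transversal $T$ of that box contains a nontrivial continuum. This contradicts Lemma~\ref{basin}.

Now form the space $\hat X$ for $f^{-1}$. The preimage of $A$ in it is a nonempty compact invariant union of leaves, and these leaves are acyclic by Lemma~\ref{acyclic}. By Lemma~\ref{smith}, the preimage is itself acyclic. But a nonempty compact space has $H^0_c\ne0$.
\end{proof}

\begin{thebibliography}{AFW}

\bibitem[Al]{Al} P. Alexandroff, \emph{Dimensionstheorie}, Math. Ann. 106 (1932), 161--238.

\bibitem[Ar]{Ar} A. Artigue, \emph{An expansive homeomorphism of a 3-manifold with a local stable set that is not locally connected}, arXiv:1801.08803.

\bibitem[ABP]{ABP} A. Artigue, J. Brum and R. Potrie, \emph{Local product structure for expansive homeomorphisms}, Topology Appl. 156 (2009), 674--685.

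\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem[BM]{BM} M. Barge and B. F. Martensen, \emph{Classification of expansive attractors on surfaces}, Ergodic Theory Dynam. Systems 31 (2011), 1619--1639.

\bibitem[Br]{Br} G. E. Bredon, \emph{Sheaf theory}, second edition, Springer, 1997.

\bibitem[Fa]{Fa} A. Fathi, \emph{Expansiveness, hyperbolicity and Hausdorff dimension}, Comm. Math. Phys. 126 (1989), 249--262.

\bibitem[FRH]{FRH} T. Fisher and J. Rodriguez Hertz, \emph{Quasi-Anosov diffeomorphisms of 3-manifolds}, Trans. Amer. Math. Soc. 361 (2009), 3707--3720.

\bibitem[FR]{FR} J. Franks and C. Robinson, \emph{A quasi-Anosov diffeomorphism that is not Anosov}, Trans. Amer. Math. Soc. 223 (1976), 267--278.

\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and 3-manifolds}, Proceedings of the International Congress of Mathematicians (Kyoto, 1990), 609--619.

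\bibitem[GZ]{GZ} V. Grines and E. Zhuzhoma, \emph{On structurally stable diffeomorphisms with codimension one expanding attractors}, Trans. Amer. Math. Soc. 357 (2005), 617--667.

\bibitem[Hi1]{Hi1} K. Hiraide, \emph{Expansive homeomorphisms of compact surfaces are pseudo-Anosov}, Osaka J. Math. 27 (1990), 117--162.

\bibitem[Hi2]{Hi2} K. Hiraide, \emph{Expansive homeomorphisms with the pseudo-orbit tracing property of $n$-tori}, J. Math. Soc. Japan 41 (1989), 357--389.

\bibitem[Le]{Le} J. Lewowicz, \emph{Expansive homeomorphisms of surfaces}, Bol. Soc. Brasil. Mat. 20 (1989), 113--133.

\bibitem[Li]{Li} T. Li, \emph{Commutator subgroups and foliations without holonomy}, Proc. Amer. Math. Soc. 130 (2002), 2471--2477.

\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{Quasi-Anosov diffeomorphisms and hyperbolic manifolds}, Trans. Amer. Math. Soc. 229 (1977), 351--370.

\bibitem[Om]{Om} J. Ombach, \emph{Equivalent conditions for hyperbolic coordinates}, Topology Appl. 23 (1986), 87--90.

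\bibitem[Pl]{Pl} R. V. Plykin, \emph{On the geometry of hyperbolic attractors of smooth cascades}, Russian Math. Surveys 39 (1984), no.~6, 85--131.

\bibitem[RH]{RH} F. Rodriguez Hertz and J. Rodriguez Hertz, \emph{Expansive attractors on surfaces}, Ergodic Theory Dynam. Systems 26 (2006), 291--302.

\bibitem[RUV]{RUV} J. Rodriguez Hertz, R. Ures and J. L. Vieitez, \emph{On manifolds supporting quasi-Anosov diffeomorphisms}, C. R. Math. Acad. Sci. Paris 334 (2002), 321--323.

\bibitem[V1]{V1} J. L. Vieitez, \emph{Expansive homeomorphisms and hyperbolic diffeomorphisms on 3-manifolds}, Ergodic Theory Dynam. Systems 16 (1996), 591--622.

\bibitem[V2]{V2} J. L. Vieitez, \emph{Lyapunov functions and expansive diffeomorphisms on 3D-manifolds}, Ergodic Theory Dynam. Systems 22 (2002), 601--632.

\bibitem[V3]{V3} J. L. Vieitez, \emph{A 3D-manifold with a uniform local product structure is $T^3$}, Publ. Mat. Urug. 8 (1999), 47--62.

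\bibitem[Wi]{Wi} R. L. Wilder, \emph{Topology of manifolds}, Amer. Math. Soc. Colloq. Publ. 32, 1949.

\end{thebibliography}

\end{document}
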